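\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Sym}{\mathrm{Sym}^+_n}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\llcorner}
\newcommand{\ld}{[\![}
\newcommand{\rd}{]\!]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Decomposition of minimizing currents and of varifolds]
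{Decomposition of mass minimizing normal currents and of diffuse varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every mass minimizing real normal current in a Riemannian manifold, of any dimension and codimension, is an integral of pieces of $C^1$ submanifolds with no loss of mass. This is a higher dimensional counterpart of Smirnov's decomposition in curves, which is known to fail for general normal currents. The same holds for every varifold with locally bounded first variation, with no assumption on its density, and for every closed strongly positive current on a complex manifold. The regularity $C^1$ of the pieces is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Our main results are Theorems~\ref{th_currents} and~\ref{th_varifolds}. Informally, the first says that a real normal current which minimizes mass is a superposition of pieces of surfaces of its own dimension, and that no mass cancels in the superposition. The second says the same about an arbitrary varifold with locally bounded first variation. Both hold in every dimension and codimension, in any Riemannian manifold, and both allow the measures involved to be completely diffuse.

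In dimension one such a structure is common to all normal currents. Smirnov~\cite{Smirnov} decomposed them in curves in Euclidean space, and Paolini and Stepanov~\cite{PS12,PS13} did so in complete metric spaces. In the latter work the decomposition is what turns a current of least mass into an optimal transport along geodesics; see also~\cite{Bangert}. Whether currents of higher dimension can be decomposed was asked by Morgan~\cite{Brothers}. Zworski~\cite{Zworski} showed that one cannot expect the pieces to be integral currents with the mass of the boundary preserved, so the question became one about rectifiable pieces. In this form it has a positive answer in codimension one, see~\cite{AlbMar}. In the remaining dimensions the answer is negative: for every $k\geq 2$, Schioppa~\cite{Schioppa} constructed a normal $k$-current in $\R^{k+2}$ with purely $2$-unrectifiable support.

We show that this cannot happen for the solutions of the real Plateau problem, or for the minimizers in a real homology class studied by Federer~\cite{Federer74}. Such minimizers need not be rectifiable. They are known to form laminations under additional hypotheses on a calibration~\cite{BangertCui}, but in general they do not, even in $\C^2$~\cite{Dujardin}. Their mass is comparable to that of integral minimizers~\cite{GMRT}, which however says nothing about their structure. For varifolds, the rectifiability theorem of Allard~\cite{Allard} and its extension by Ambrosio and Soner~\cite{AmbSon} describe the part where the density is positive. Theorem~\ref{th_varifolds} describes the whole varifold, and Allard's theorem follows from it.

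Our argument is unrelated to those used in dimension one. A minimizer carries a nonnegative symmetric tensor whose divergence is a measure, and the image of this tensor contains the tangent planes. We transport Lebesgue measure optimally onto the mass measure, and prove that the image of the differential of the transport map contains the image of the tensor (Proposition~\ref{prop_rank}). The required surfaces are then images of surfaces in the source. Testing a nonnegative tensor with the Hessian of a Monge--Amp\`ere potential is a known device: it underlies Krylov's estimates~\cite{Krylov}, Serre's compensated integrability~\cite{Serre}, and the transport proof of the Michael--Simon inequality~\cite{BreEic}. Here it is used to control the rank of a degenerate Hessian. The foliation of the source relies on Alberti's Lusin type theorem~\cite{Alberti}; compare~\cite{AlbMas}.

Appendix~\ref{sec_appl} contains applications to positive currents, to polynomial hulls and to semimartingales. For instance, a nontrivial polynomial hull, which may contain no analytic disc, always contains a piece of $C^1$ surface of positive area with complex tangent planes. In Appendix~\ref{sec_sharp} we show that no modulus of continuity can be prescribed for the tangent planes of the pieces. In contrast with~\cite{PS12}, our proof needs a finite-dimensional smooth ambient space, and we make no claim about general metric spaces.

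\section{Notation and preliminaries}

Throughout, $E$ is a smooth $n$-dimensional Riemannian manifold without boundary, second countable but not necessarily complete, and $1\leq k\leq n$. We write $\HH^k$ for the Hausdorff measure and $\LL^n$ for the Lebesgue measure. The cone of nonnegative symmetric $n\times n$ matrices is $\Sym$, and $\im a$ is the image of a matrix $a$. A Borel set is \emph{purely $k$-unrectifiable} if it meets every $k$-dimensional $C^1$ submanifold in an $\HH^k$-null set.

\subsection{Currents and varifolds}

Let $G_k(E)$ be the bundle of pairs $(y,\xi)$, where $y\in E$ and $\xi$ is a unit simple $k$-vector tangent at $y$. A \emph{$k$-varifold} is a positive Radon measure $V$ on $G_k(E)$, and $\mu_V$ is its projection on $E$. Orientations are kept only for convenience. An unoriented varifold lifts to $G_k(E)$ by giving equal weight to the two orientations, and our results apply to it through this lift. The first variation
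\[
\delta V(X):=\int \operatorname{div}_{\spn\xi}X(y)\,dV(y,\xi)
\]
is \emph{locally bounded} if for each compact $K\subset E$ there is a $C$ such that $|\delta V(X)|\leq C\|X\|_\infty$ for all smooth vector fields $X$ supported in $K$.

Currents have real coefficients, and their mass $\MM$ is the one of~\cite{Federer}, dual to the comass. A current of locally finite mass is written $T=\tau\mu_T$, where $\mu_T$ is its mass measure and $\tau(y)$ lies in the convex hull of the unit simple $k$-vectors. It is \emph{locally normal} if $\partial T$ has locally finite mass too. To a varifold $V$ we associate the current
\[
T_V(\omega):=\int\langle\omega(y),\xi\rangle\,dV(y,\xi).
\]

\begin{lemma}\label{lm_lift}
For each $k$-current $T$ of locally finite mass there is a $k$-varifold $V$ with $T_V=T$ and $\mu_V=\mu_T$.
\end{lemma}

\begin{proof}
Choose a Borel orthonormal frame, so that all fibers of $G_k(E)$ are identified with one compact set $G$. The barycenter is a continuous map from the compact metrizable space of probability measures on $G$ onto the convex hull of $G$. It therefore has a Borel right inverse $\sigma$. Put $V:=\int \delta_y\otimes\sigma(\tau(y))\,d\mu_T(y)$.
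\end{proof}

\subsection{Convex functions}

We use the following standard facts about a convex function $f$ on an open convex subset of $\R^n$. Its distributional Hessian $D^2f$ is a Radon measure with values in $\Sym$. We denote by $\nabla^2f$ the density of the absolutely continuous part of $D^2f$. By Alexandrov's theorem \cite[Theorem~14.25]{Villani}, at almost every $x$ the function $f$ is differentiable and its subdifferential satisfies
\begin{equation}\label{eq_alex}
\sup_{p\in\partial f(x+h)}|p-\nabla f(x)-\nabla^2f(x)h|=o(|h|)\qquad\text{as }h\to0 .
\end{equation}
We call such points \emph{regular}. If convex functions $f_j$ converge locally uniformly to $f$, then $\nabla f_j\to\nabla f$ a.e., and $D^2f_j\to D^2f$ in duality with compactly supported continuous functions.

Let $Q:=(0,1)^n$. By Brenier's theorem~\cite{Brenier}, for every compactly supported probability measure $\nu$ on $\R^n$ there is a convex function $\psi$ on $Q$ with $(\nabla\psi)_\#(\LL^n\res Q)=\nu$. Its Lipschitz constant is at most $\max\{|y|: y\in\supp\nu\}$.

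\subsection{Two theorems of Lusin type}\label{sub_lusin}

Let $U\subset\R^N$ be open and bounded, and let $\eps>0$.
\begin{itemize}
\item[(L1)] If $F\colon U\to\R^n$ is approximately differentiable a.e., with approximate differential $DF$, then there is a $C^1$ map $F'$ such that $F'=F$ and $DF'=DF$ outside a set of measure less than $\eps$ \cite[3.1.16]{Federer}.
\item[(L2)] If $B$ is any Borel field of $m\times N$ matrices on $U$, then there is a $C^1$ map $g\colon U\to\R^m$ such that $Dg=B$ outside a set of measure less than $\eps$ \cite[Theorem~1]{Alberti}.
\end{itemize}

\section{Admissible tensors}

Let $\Omega\subset\R^n$ be open. By a \emph{tensor} on $\Omega$ we mean a Radon measure $A$ with values in $\Sym$. We write it as $A=a\mu$, where $\mu:=\tr A$ and $a\colon\Omega\to\Sym$ is Borel with $\tr a=1$. The only property of minimizers that we shall use is the following one.

\begin{definition}\label{def_adm}
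A tensor $A=a\mu$ is \emph{admissible} if for each compact $K\subset\Omega$ there is a constant $C$ such that
\[
\Big|\int\tr(a\,D^2\varphi)\,d\mu\Big|\leq C\big(\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\big)
\]
for all smooth functions $\varphi$ supported in $K$.
\end{definition}

\begin{remark}\label{rem_rows}
A tensor whose divergence is a Radon measure is admissible. Its rows are then locally normal one-dimensional currents, and each of them can be decomposed in curves. This alone does not produce surfaces. Indeed, the $2$-current in $\R^3$ recently constructed in~\cite{ABMT} has tangent planes spanned by the directions of two families of curves, yet it is not a superposition of pieces of surfaces. We must therefore use symmetry and positivity in an essential way.
\end{remark}

\begin{lemma}\label{lm_local}
Let $a\mu$ be admissible and let $\chi\in C_c^\infty(\Omega)$, $\chi\geq0$. Then there is a constant $C$ such that
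\[
\int\tr(a\,D^2\varphi)\,\chi\,d\mu\leq C\|\nabla\varphi\|_\infty
\]
for all $\varphi\in C^\infty(\R^n)$ with bounded gradient.
\end{lemma}

\begin{proof}
After subtracting a constant we have $|\varphi|\leq \operatorname{diam}(\supp\chi)\|\nabla\varphi\|_\infty$ on $\supp\chi$. Now use the identity
\[
\chi\tr(aD^2\varphi)=\tr\big(aD^2(\chi\varphi)\big)-2\langle a\nabla\chi,\nabla\varphi\rangle-\varphi\tr(aD^2\chi).
\]
The integral of the first term on the right is bounded by admissibility. The integrals of the other two are bounded because $\mu(\supp\chi)$ is finite.
\end{proof}

In the next lemma $\Omega$ carries a smooth Riemannian metric, as it does when it is a chart of $E$.

\begin{lemma}\label{lm_tensor}
Let $V$ be a $k$-varifold in $\Omega$, and let $\Pi\colon G_k(\Omega)\to\Sym$ be continuous with $\im\Pi(y,\xi)=\spn\xi$. Let $A=a\mu$ be the projection on $\Omega$ of the measure $\Pi V$.
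\begin{itemize}
\item[(i)] One has $\mu_V\ll\mu$, and $\spn\xi\subset\im a(y)$ for $V$-a.e.\ $(y,\xi)$.
\item[(ii)] Let $\Pi(y,\xi):=\sum_{j=1}^k e_j\otimes e_j$, where $(e_j)$ is a basis of $\spn\xi$ orthonormal for the metric at $y$. If $V$ has locally bounded first variation, then $A$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\tr\Pi>0$, we have $\mu_V\ll\mu$. Let $P(y)$ be the Euclidean orthogonal projection onto $\ker a(y)$. Then
\[
\int\tr\big(P(y)\Pi(y,\xi)\big)\,dV=\int\tr(Pa)\,d\mu=0 .
\]
The integrand on the left is nonnegative. Hence $P\Pi=0$ holds $V$-a.e., which proves~(i).

For (ii), let $X$ be the Riemannian gradient of $\varphi$ and let $\Gamma^l_{ij}$ be the Christoffel symbols. Then
\[
\delta V(X)=\int\sum_{i,j}\Big(\partial_{ij}\varphi-\sum_l\Gamma^l_{ij}\partial_l\varphi\Big)a_{ij}\,d\mu .
\]
Both $\delta V(X)$ and the term containing the $\Gamma^l_{ij}$ are bounded by $C\|\nabla\varphi\|_\infty$.
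\end{proof}

We next introduce the class of currents to be decomposed.

\begin{definition}\label{def_min}
A locally normal $k$-current $T$ in $E$ is \emph{$\Lambda$-minimizing} if each point has a relatively compact open neighborhood $U$ on which, for some $\Lambda\geq0$,
\begin{equation}\label{eq_min}
\mu_T(U)\leq\mu_{T+\partial S}(U)+\Lambda\,\MM(S)
\end{equation}
for every normal $(k+1)$-current $S$ with compact support in $U$.
\end{definition}

\begin{remark}\label{rem_min}
With $\Lambda=0$ this covers the normal currents of least mass with a given boundary, those of least mass in a real homology class, and calibrated currents. Nothing is required of $\partial T$ besides locally finite mass. Its support may be the whole of $E$.
\end{remark}

\begin{lemma}\label{lm_firstvar}
Let $T$ be $\Lambda$-minimizing. Then every varifold $V$ with $T_V=T$ and $\mu_V=\mu_T$ has locally bounded first variation.
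\end{lemma}

\begin{proof}
Let $U$ and $\Lambda$ be as in~\eqref{eq_min}. Let $X$ be a smooth vector field with compact support in $U$, and let $\Phi_t$ be its flow. Define
\[
S_t(\omega):=\int_0^tT(\Phi_s^*\iota_X\omega)\,ds,\qquad
R_t(\omega):=\int_0^t\partial T(\Phi_s^*\iota_X\omega)\,ds .
\]
Both currents are supported in $\supp X$, and Cartan's formula gives $\Phi_{t\#}T-T=\partial S_t+R_t$. Moreover,
\[
\MM(S_t)\leq|t|\,\|X\|_\infty\,\mu_T(U)+O(t^2),\qquad
\MM(R_t)\leq|t|\,\|X\|_\infty\,\mu_{\partial T}(U)+O(t^2).
\]
In particular $S_t$ is normal. Since $T=T_V$ and $\mu_V=\mu_T$,
\[
\mu_{\Phi_{t\#}T}(U)\leq\int_{G_k(U)}|(\Lambda_kD\Phi_t(y))\xi|\,dV(y,\xi)=\mu_T(U)+t\,\delta V(X)+O(t^2).
\]
Applying~\eqref{eq_min} to $T+\partial S_t=\Phi_{t\#}T-R_t$, we obtain
\[
0\leq t\,\delta V(X)+|t|\,\|X\|_\infty\big(\mu_{\partial T}(U)+\Lambda\mu_T(U)\big)+O(t^2).
\]
Let $t\to0$ from both sides, and conclude with a partition of unity.
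\end{proof}

\section{Superpositions of patches}

A \emph{$k$-patch} is a pair $\theta=(K,\xi)$ of the following kind. The set $K$ is a compact, possibly empty, subset of an embedded $k$-dimensional $C^1$ submanifold $\Sigma\subset E$. The field $\xi$ is a continuous field of unit $k$-vectors on $K$ with $\spn\xi(y)=T_y\Sigma$. A patch defines a rectifiable current of multiplicity one and a rectifiable varifold,
\[
\ld\theta\rd(\omega):=\int_K\langle\omega,\xi\rangle\,d\HH^k,\qquad
\int h\,dV_\theta:=\int_Kh(y,\xi(y))\,d\HH^k(y).
\]
A \emph{family of patches} consists of a $\sigma$-finite measure space $(I,\eta)$ and of patches $\theta_\lambda=(K_\lambda,\xi_\lambda)$, $\lambda\in I$, such that $\lambda\mapsto\int h\,dV_{\theta_\lambda}$ is measurable for every Borel function $h\geq0$ on $G_k(E)$.

\begin{definition}\label{def_dec}
A varifold $V$ is \emph{decomposable in patches} if for some family of patches
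\begin{equation}\label{eq_decV}
V=\int_IV_{\theta_\lambda}\,d\eta(\lambda).
\end{equation}
A current $T$ of locally finite mass is \emph{decomposable in patches} if for some family of patches
\begin{equation}\label{eq_decT}
T=\int_I\ld\theta_\lambda\rd\,d\eta(\lambda)\qquad\text{and}\qquad
\mu_T=\int_I\HH^k\res K_\lambda\,d\eta(\lambda).
\end{equation}
\end{definition}

\begin{remark}\label{rem_dec}
If $T=T_V$ and $\mu_T=\mu_V$, then~\eqref{eq_decV} implies~\eqref{eq_decT}. A varifold which is a countable sum of decomposable varifolds is decomposable: take the disjoint union of the families.
\end{remark}

All the results of the paper are derived from the next statement.

\begin{theorem}\label{th_tensor}
Let $\Omega\subset\R^n$ be an open set with a smooth Riemannian metric, and let $a\mu$ be an admissible tensor on $\Omega$. Let $V$ be a $k$-varifold in $\Omega$ such that
\begin{equation}\label{eq_subord}
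\mu_V\ll\mu\qquad\text{and}\qquad\spn\xi\subset\im a(y)\quad\text{for $V$-a.e.\ }(y,\xi).
\end{equation}
Then $V$ is decomposable in patches.
\end{theorem}

\begin{corollary}\label{co_tensor}
Let $a\mu$ be an admissible tensor. The restriction of $\mu$ to $\{\rank a=k\}$ is an integral of measures $\HH^k\res K_\lambda$ carried by $k$-patches tangent to $\im a$. The restriction of $\mu$ to $\{\rank a\geq k\}$ vanishes on purely $k$-unrectifiable sets.
\end{corollary}

\begin{proof}
On $\{\rank a\geq k\}$ choose a Borel field of unit simple $k$-vectors $\xi(y)$ with $\spn\xi(y)\subset\im a(y)$. Apply Theorem~\ref{th_tensor} to the images under $y\mapsto(y,\xi(y))$ of the two restrictions of $\mu$.
\end{proof}

\begin{remark}
For $k=n$ the corollary says that $\mu$ is absolutely continuous where $a$ is invertible. This case is known, see~\cite{Krylov,DPR}.
\end{remark}

The proof of Theorem~\ref{th_tensor} rests on two propositions. The first is the heart of the paper.

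\begin{proposition}\label{prop_rank}
Let $\mu$ be a compactly supported probability measure on $\R^n$, and let $a\colon\R^n\to\Sym$ be Borel with $\tr a=1$. Suppose that
\begin{equation}\label{eq_global}
\int\tr(a\,D^2\varphi)\,d\mu\leq C\|\nabla\varphi\|_\infty
\end{equation}
for all convex $\varphi\in C^\infty(\R^n)$ with bounded gradient. Then there is a convex function $\psi$ on $Q$ such that $(\nabla\psi)_\#(\LL^n\res Q)=\mu$ and
\begin{equation}\label{eq_rank}
\im a(\nabla\psi(x))\subset\im\nabla^2\psi(x)\qquad\text{for a.e.\ }x\in Q .
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho_\eps$, $0<\eps<1$, be standard even mollifiers. Put
\[
m_\eps:=\rho_\eps*\mu,\qquad \mu_\eps:=m_\eps\LL^n,\qquad a_\eps:=\frac{\rho_\eps*(a\mu)}{m_\eps}\quad\text{on }\{m_\eps>0\}.
\]
Then $a_\eps\in\Sym$ and $\tr a_\eps=1$. Let $\psi_\eps$ be convex on $Q$, equal to zero at the center of $Q$, with $(\nabla\psi_\eps)_\#(\LL^n\res Q)=\mu_\eps$. The functions $\psi_\eps$ are uniformly Lipschitz. Along a sequence $\eps\to0$, to which we restrict from now on, they converge uniformly to a convex function $\psi$. As $\nabla\psi_\eps\to\nabla\psi$ a.e., we have $(\nabla\psi)_\#(\LL^n\res Q)=\mu$. Set
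\[
b_\eps:=a_\eps\circ\nabla\psi_\eps,\qquad b:=a\circ\nabla\psi .
\]

\emph{Step 1.} We claim that for every $\zeta\in C_c(Q;\R^n)$
\begin{equation}\label{eq_step1}
\Big(\int_Q\langle b_\eps\zeta,\zeta\rangle^{1/2}dx\Big)^2\leq C\sqrt n\int_Q\zeta\otimes\zeta:dD^2\psi_\eps .
\end{equation}
The function
\[
\varphi_\eps(y):=\sup_{x\in Q}\big(\langle x,y\rangle-\psi_\eps(x)\big)
\]
is convex and $\sqrt n$-Lipschitz on $\R^n$. We apply~\eqref{eq_global} to $\rho_\eps*\varphi_\eps$. Since the singular part of $D^2\varphi_\eps$ is nonnegative, this gives
\begin{equation}\label{eq_test}
\begin{aligned}
\int\tr(a_\eps\nabla^2\varphi_\eps)\,d\mu_\eps&\leq\int\big(\rho_\eps*(a\mu)\big):dD^2\varphi_\eps\\
&=\int\tr\big(a\,D^2(\rho_\eps*\varphi_\eps)\big)\,d\mu\leq C\sqrt n .
\end{aligned}
\end{equation}

Because $\mu_\eps\ll\LL^n$, for a.e.\ $x\in Q$ the point $x$ is regular for $\psi_\eps$ and the point $y:=\nabla\psi_\eps(x)$ is regular for $\varphi_\eps$. Fix such an $x$, and let $M:=\nabla^2\psi_\eps(x)$ and $M':=\nabla^2\varphi_\eps(y)$. For small $h$ choose $y_h\in\partial\psi_\eps(x+h)$. Then $x+h\in\partial\varphi_\eps(y_h)$, and in particular $x=\nabla\varphi_\eps(y)$. Using~\eqref{eq_alex} for both functions, we get
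\[
y_h-y=Mh+o(|h|),\qquad h=M'(y_h-y)+o(|h|).
\]
Hence $M$ is invertible and $M'=M^{-1}$. After the change of variable $y=\nabla\psi_\eps(x)$, inequality~\eqref{eq_test} reads
\[
\int_Qf_\eps\,dx\leq C\sqrt n,\qquad\text{where }f_\eps:=\tr\big(b_\eps(\nabla^2\psi_\eps)^{-1}\big).
\]
The nonnegative matrix $M^{-1/2}b_\eps M^{-1/2}$ is bounded by its trace times the identity. In other words, $b_\eps\leq f_\eps\nabla^2\psi_\eps$ a.e. The Cauchy--Schwarz inequality now gives
\[
\Big(\int_Q\langle b_\eps\zeta,\zeta\rangle^{1/2}dx\Big)^2\leq\int_Qf_\eps\,dx\int_Q\langle\nabla^2\psi_\eps\,\zeta,\zeta\rangle\,dx ,
\]
and~\eqref{eq_step1} follows since $\nabla^2\psi_\eps\,\LL^n\leq D^2\psi_\eps$.

\emph{Step 2.} We show that $b_\eps\to b$ in $L^2(Q)$. Let $c$ be a continuous matrix field on $\R^n$ with compact support. By Jensen's inequality,
\[
\int_Q|b_\eps-c\circ\nabla\psi_\eps|^2dx=\int|a_\eps-c|^2d\mu_\eps\leq\iint|a(z)-c(y)|^2\rho_\eps(y-z)\,dy\,d\mu(z).
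\]
The right-hand side tends to $\int|a-c|^2d\mu$. Furthermore, $c\circ\nabla\psi_\eps\to c\circ\nabla\psi$ in $L^2(Q)$, and $\|c\circ\nabla\psi-b\|_{L^2(Q)}=\|c-a\|_{L^2(\mu)}$. Therefore
\[
\limsup_{\eps\to0}\|b_\eps-b\|_{L^2(Q)}\leq2\|a-c\|_{L^2(\mu)},
\]
and the right-hand side can be made arbitrarily small.

\emph{Step 3.} By Step 2 and the weak convergence of the Hessians, we may pass to the limit in~\eqref{eq_step1}:
\begin{equation}\label{eq_step3}
\Big(\int_Q\langle b\zeta,\zeta\rangle^{1/2}dx\Big)^2\leq C\sqrt n\int_Q\zeta\otimes\zeta:dD^2\psi .
\end{equation}
By approximation in $L^2(\LL^n+|D^2\psi|)$, this inequality extends to bounded Borel fields $\zeta$ with compact support in $Q$. Let $Z$ be a Lebesgue null Borel set which carries the singular part of $D^2\psi$ and contains all nonregular points. For $x\notin Z$ let $P(x)$ be the orthogonal projection onto $\ker\nabla^2\psi(x)$. Take $\zeta:=1_KPe$, where $K\subset Q\setminus Z$ is compact and $e\in\R^n$. The right-hand side of~\eqref{eq_step3} then vanishes, so that $bPe=0$ a.e.\ in $K$. As $K$ and $e$ are arbitrary, $\ker\nabla^2\psi\subset\ker b$ a.e.\ in $Q$. Taking orthogonal complements, we obtain~\eqref{eq_rank}.
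\end{proof}

The second proposition converts information on the image of a differential into a decomposition.

\begin{proposition}\label{prop_foliate}
Let $\Omega\subset\R^n$ be an open set with a smooth Riemannian metric, and let $U\subset\R^N$, $N>k$, be open and bounded. Let $(F,\xi)\colon U\to G_k(\Omega)$ be a Borel map, and let $w\in L^1(U)$ be nonnegative. Suppose that $F$ is approximately differentiable a.e., and that
\[
\spn\xi(z)\subset\im DF(z)\qquad\text{for a.e.\ $z$ with }w(z)>0 .
\]
Then the varifold $(F,\xi)_\#(w\LL^N\res U)$ is decomposable in patches.
\end{proposition}

\begin{proof}
For a.e.\ $z\in\{w>0\}$ the space
\[
W(z):=\big\{v\in(\ker DF(z))^\perp: DF(z)v\in\spn\xi(z)\big\}
\]
has dimension $k$, and $DF(z)$ maps it isomorphically onto $\spn\xi(z)$. Choose a Borel field $B(z)$ of linear surjections $\R^N\to\R^{N-k}$ with $\ker B(z)=W(z)$ at these points.

By (L1), (L2) and Lusin's theorem, almost all of $\{w>0\}$ is covered by countably many compact subsets $K$, overlapping only in null sets, with the following properties. The functions $w$ and $\xi$ are continuous on $K$. There are $C^1$ maps $F'$ and $g$ such that on $K$
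\[
F'=F,\qquad DF'=DF,\qquad Dg=B,
\]
and the above description of $W$ holds at all points of $K$. Thus $g$ is a submersion at the points of $K$, and $(F',g)$ is an immersion there. Subdividing $K$, we may assume that on some open set $U'\supset K$ the map $g$ is a submersion, $(F',g)$ is an embedding, and $F'(U')\subset\Omega$. By Remark~\ref{rem_dec} it suffices to treat one such $K$.

For $s\in\R^{N-k}$, the map $F'$ embeds the $C^1$ submanifold $U'\cap g^{-1}(s)$ onto a $k$-dimensional $C^1$ submanifold $\Sigma_s\subset\Omega$. For $z\in K\cap g^{-1}(s)$, the tangent space of $\Sigma_s$ at $F(z)$ is $DF(z)W(z)=\spn\xi(z)$. Let $J_1(z)$ be the coarea factor of $Dg(z)$. Let $J_2(z)$ be the Jacobian of $DF(z)|_{W(z)}$, computed with the Riemannian metric in the target. The function $\vartheta:=w/(J_1J_2)$ is continuous and positive on $K$. Hence for $r>0$ the compact set
\[
F\big(\{z\in K: g(z)=s,\ \vartheta(z)\geq r\}\big)\subset\Sigma_s ,
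\]
oriented by $\xi$, is a patch $\theta_{s,r}$. For every Borel function $h\geq0$ the area formula gives
\[
\int h\,dV_{\theta_{s,r}}=\int_{K\cap g^{-1}(s)}1_{\{\vartheta\geq r\}}\,h(F,\xi)\,J_2\,d\HH^k ,
\]
which is a measurable function of $(s,r)$. Integrating first in $r$ and then using the coarea formula, we find
\begin{align*}
\int_{\R^{N-k}}\int_0^\infty\Big(\int h\,dV_{\theta_{s,r}}\Big)dr\,ds
&=\int_{\R^{N-k}}\int_{K\cap g^{-1}(s)}h(F,\xi)\frac{w}{J_1}\,d\HH^k\,ds\\
&=\int_Kh(F,\xi)\,w\,dz .
\end{align*}
This is~\eqref{eq_decV}, with $\eta$ the Lebesgue measure on $\R^{N-k}\times(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_tensor}]
By Remark~\ref{rem_dec} we may assume that $V\neq0$ and that $\mu_V$ has compact support in $\Omega$. Choose a nonnegative $\chi\in C_c^\infty(\Omega)$ which is positive on this support and satisfies $\int\chi\,d\mu=1$. We replace $\mu$ by $\chi\mu$. This preserves~\eqref{eq_subord}, and by Lemma~\ref{lm_local} it ensures~\eqref{eq_global}. Let $\psi$ be given by Proposition~\ref{prop_rank}, and write $\mu_V=w_0\mu$.

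Disintegrate $V$ as $\int\delta_y\otimes V_y\,d\mu_V(y)$, where the $V_y$ are probability measures on the fibers of $G_k(\Omega)$. There is a Borel map $(y,t)\mapsto\xi_0(y,t)$ such that $V_y$ is the image of $\LL^1\res(0,1)$ under $\xi_0(y,\cdot)$, see \cite[Lemma~3.22]{Kallenberg}. On $U:=Q\times(0,1)$ define, for a.e.\ $(x,t)$,
\[
F(x,t):=\nabla\psi(x),\qquad \xi(x,t):=\xi_0(\nabla\psi(x),t),\qquad w(x,t):=w_0(\nabla\psi(x)).
\]
Then $V=(F,\xi)_\#(w\LL^{n+1}\res U)$. By~\eqref{eq_alex} the map $F$ is approximately differentiable a.e., with $\im DF(x,t)=\im\nabla^2\psi(x)$. By~\eqref{eq_subord} and~\eqref{eq_rank},
\[
\spn\xi(x,t)\subset\im a(\nabla\psi(x))\subset\im DF(x,t)
\]
for a.e.\ $(x,t)$ with $w(x,t)>0$. Proposition~\ref{prop_foliate} completes the proof.
\end{proof}

\section{Currents and varifolds decomposable in patches}

We can now state and prove the two main results.

\begin{theorem}\label{th_currents}
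Every $\Lambda$-minimizing locally normal real $k$-current $T$ in a Riemannian manifold is decomposable in patches. That is, there is a family of compact pieces $\theta_\lambda$ of oriented $k$-dimensional $C^1$ submanifolds such that
\[
T=\int_I\ld\theta_\lambda\rd\,d\eta(\lambda),\qquad
\mu_T=\int_I\mu_{\ld\theta_\lambda\rd}\,d\eta(\lambda).
\]
In particular this holds for every normal current which minimizes mass with respect to its boundary or in its real homology class.
\end{theorem}

\begin{theorem}\label{th_varifolds}
Every $k$-varifold $V$ with locally bounded first variation in a Riemannian manifold is decomposable in patches. In particular, $\mu_V$ vanishes on every purely $k$-unrectifiable set, whatever the Hausdorff dimension of that set.
\end{theorem}

\begin{remark}
For $2\leq k\leq n-2$, the current of~\cite{Schioppa} shows that minimality cannot be dropped from Theorem~\ref{th_currents}. Conversely, the theorem shows that no smooth Riemannian metric makes that current $\Lambda$-minimizing.
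\end{remark}

\begin{remark}\label{rem_boundary}
Theorem~\ref{th_currents} gives no control on the boundaries of the patches. Unlike in dimension one, a decomposition in locally integral currents that preserves the mass of the boundary is in general impossible, even for minimizers. Indeed, for the closed positive current of Corollary~\ref{co_sharp} the pieces would be closed, positive and locally integral. They would be holomorphic curves by King's theorem~\cite{King}, and the corollary excludes this.
\end{remark}

\begin{remark}
Allard's rectifiability theorem~\cite{Allard} follows from Theorem~\ref{th_varifolds}. If the upper $k$-density of $\mu_V$ is positive $\mu_V$-a.e., then $\mu_V$ is carried by a set of $\sigma$-finite $\HH^k$ measure. Such a set lies in the union of a purely $k$-unrectifiable set, which is $\mu_V$-null, and of countably many $C^1$ submanifolds $\Sigma_j$. On each $\Sigma_j$ one has $\mu_V\ll\HH^k$ and $\spn\xi=T_y\Sigma_j$ a.e., because this is true for every patch. Thus $V$ is rectifiable.
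\end{remark}

\begin{proof}[Proof of Theorem~\ref{th_varifolds}]
Split $E$ into countably many Borel sets, each contained in a chart. In each chart, Lemma~\ref{lm_tensor} provides an admissible tensor for which the corresponding part of $V$ satisfies~\eqref{eq_subord}. Apply Theorem~\ref{th_tensor} and Remark~\ref{rem_dec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_currents}]
Let $V$ be the varifold given by Lemma~\ref{lm_lift}. By Lemma~\ref{lm_firstvar} it has locally bounded first variation, so it is decomposable by Theorem~\ref{th_varifolds}. The claim follows from Remark~\ref{rem_dec}.
\end{proof}

\appendix

\section{Applications to positive currents and to semimartingales}\label{sec_appl}

Definition~\ref{def_adm} involves only the double divergence of a tensor. For this reason Theorem~\ref{th_tensor} also applies to objects which are neither normal currents nor stationary varifolds.

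Let $E$ be a complex manifold with a Hermitian metric. A current $T$ of bidimension $(p,p)$ is \emph{strongly positive} if $T=\tau\mu_T$, where $\tau(y)$ is a convex combination of the unit $2p$-vectors which canonically orient complex $p$-planes. In bidimension $(1,1)$ and in bidegree $(1,1)$ this is the usual notion of positivity, see~\cite[Chapter~III]{Demailly}.

\begin{theorem}\label{th_positive}
Let $T$ be a strongly positive current of bidimension $(p,p)$, $p\geq1$, such that $dd^cT$ has locally finite mass; for example, let $T$ be closed or pluriharmonic. Then $T$ is decomposable in $2p$-patches whose tangent planes are complex and canonically oriented.
\end{theorem}

\begin{proof}
Repeat the proof of Lemma~\ref{lm_lift} with a unitary frame, taking for $G$ the set of complex planes. This gives a varifold $V$, concentrated on canonically oriented complex planes, with $T_V=T$ and $\mu_V=\mu_T$.

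In a holomorphic chart, let $\beta$ be the Euclidean K\"ahler form. Put $\Pi(y,\xi):=|\xi|_eP_\xi$, where $|\xi|_e$ is the Euclidean norm and $P_\xi$ is the Euclidean orthogonal projection onto $\spn\xi$. When $\xi$ orients a complex plane canonically,
\[
\langle dd^c\varphi\wedge\beta^{p-1},\xi\rangle=c_p\tr\big(\Pi(y,\xi)D^2\varphi\big)
\]
for a constant $c_p>0$. So the tensor $a\mu$ of Lemma~\ref{lm_tensor} satisfies
\[
c_p\Big|\int\tr(aD^2\varphi)\,d\mu\Big|=\big|T\big(dd^c(\varphi\beta^{p-1})\big)\big|=\big|(dd^cT)(\varphi\beta^{p-1})\big|\leq C\|\varphi\|_\infty ,
\]
and it is admissible. By Lemma~\ref{lm_tensor}(i), Theorem~\ref{th_tensor} and Remark~\ref{rem_dec}, both $V$ and $T$ are decomposable.

For $\eta$-a.e.\ $\lambda$, the field $\xi_\lambda$ orients a complex plane canonically at $\HH^{2p}$-a.e.\ point of $K_\lambda$. Replace $K_\lambda$ by the support of $\HH^{2p}\res K_\lambda$. By continuity of $\xi_\lambda$, the same then holds at every point.
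\end{proof}

The polynomial hull $\widehat K$ of a compact set $K\subset\C^m$ can be larger than $K$ without containing any analytic disc~\cite{Stolzenberg,Wermer}. A first order analytic structure is nevertheless always present.

\begin{corollary}\label{co_hull}
Let $x\in\widehat K\setminus K$. Every neighborhood of $x$ contains a compact subset of $\widehat K$ of positive area which lies on a $C^1$ surface and at whose points the tangent planes of that surface are complex lines.
\end{corollary}

\begin{proof}
By a theorem of Duval and Sibony~\cite{DuvSib}, there are a probability measure $\sigma$ on $K$ and a compactly supported positive current $T$ of bidimension $(1,1)$ with $dd^cT=\sigma-\delta_x$. In particular $x\in\supp T$.

We check that $\supp T\subset\widehat K$. Given $y\notin\widehat K$, choose a polynomial $P$ and an $\eps>0$ such that $v:=|P|^2+\eps|z|^2$ satisfies $v(y)>c:=\max_{\widehat K}v$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,c]$ and $\chi'>0$ on $(c,\infty)$. The form $dd^c(\chi\circ v)$ is nonnegative, and it is strictly positive near $y$. The value of $T$ on it is $\int\chi\circ v\,d\sigma-\chi(v(x))=0$. So $T=0$ near $y$.

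Thus $\mu_T(B\cap\widehat K)>0$ for each closed ball $B$ centered at $x$. By Theorem~\ref{th_positive}, some patch with complex tangent planes meets $B\cap\widehat K$ in a set of positive area.
\end{proof}

The last application concerns degenerate diffusions. For $k=n$ it is the absolute continuity of occupation measures which follows from Krylov's estimates~\cite{Krylov}.

\begin{theorem}\label{th_mart}
Let $X$ be a continuous semimartingale in $\R^n$. Write its quadratic variation as $d[X]_t=\alpha_t\,dq_t$, where $q:=\tr[X]$. If $N\subset\R^n$ is purely $k$-unrectifiable, then almost surely
\[
\int_0^\infty1_N(X_t)\,1_{\{\rank\alpha_t\geq k\}}\,dq_t=0 .
\]
\end{theorem}

\begin{proof}
Write $X=X_0+M+B$, with $M$ a local martingale and $B$ of finite variation. By localization it is enough to work up to a bounded stopping time $\varsigma$, until which $M$, $q$ and the total variation of $B$ are bounded. Consider the tensor
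\[
a\mu:=\mathbb E\int_0^\varsigma\alpha_t\,\delta_{X_t}\,dq_t .
\]
For $\varphi\in C_c^\infty(\R^n)$, It\^o's formula gives
\[
\frac12\int\tr(aD^2\varphi)\,d\mu=\mathbb E\big[\varphi(X_\varsigma)-\varphi(X_0)\big]-\mathbb E\int_0^\varsigma\langle\nabla\varphi(X_t),dB_t\rangle .
\]
Hence $a\mu$ is admissible. As in Lemma~\ref{lm_tensor}(i), we have $\im\alpha_t\subset\im a(X_t)$ almost everywhere with respect to $dq_t\,d\mathbb P$ on $\{t\leq\varsigma\}$. The expectation of the integral in the statement, taken up to $\varsigma$, is therefore at most $\mu(N\cap\{\rank a\geq k\})$. This is zero by Corollary~\ref{co_tensor}.
\end{proof}

\section{Optimality of the regularity of patches}\label{sec_sharp}

Let $\omega\colon[0,\infty)\to[0,\infty)$ be continuous, concave and strictly increasing, with $\omega(0)=0$. A map is of class $C^{1,\omega}$ if locally its differential has a modulus of continuity bounded by a multiple of $\omega$. In this appendix $|\cdot|$ also denotes the Lebesgue measure on the line.

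\begin{proposition}\label{prop_sharp}
There are a nonaffine convex function $u$ on $\R^2$ and a Borel set $N\subset\R^2$ carrying the measure $\Delta u$, such that $|c^{-1}(N)|=0$ for every $C^{1,\omega}$ curve $c$ with nowhere vanishing derivative.
\end{proposition}

\begin{proof}
For $m\in\N$ let $\mathcal C_m$ be the set of $C^1$ curves $c\colon[0,1]\to\overline B_m$ such that
\[
1/m\leq|c'|\leq m,\qquad|c'(s)-c'(t)|\leq m\,\omega(|s-t|).
\]
The sets $\mathcal C_m$ increase with $m$ and are compact in $C^1$. We shall repeatedly use a consequence of Fatou's lemma: if $c_j\to c$ uniformly on a bounded interval, $Z$ is closed, and $Z_j$ is the $1/j$-neighborhood of $Z$, then
\begin{equation}\label{eq_usc}
\limsup_j|c_j^{-1}(Z_j)|\leq|c^{-1}(Z)| .
\end{equation}

\emph{Step 1.} Let $\Gamma\subset\R^2$ be a lattice in which no two nonzero vectors are orthogonal. This is the case whenever the three distinct entries of the Gram matrix of a basis are rationally independent. Let $Z$ be the union of the edges of the Voronoi cells of $\Gamma$.

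No line contains two edges. Indeed, two such edges would correspond to two pairs of adjacent lattice points, both symmetric about that line. Twice the difference of their midpoints is a lattice vector orthogonal to the difference of either pair, so it vanishes. Since no lattice point lies between adjacent ones, the two pairs coincide.

The function $p:=-\frac12\dist(\cdot,\Gamma)^2$ is bounded and Lipschitz, and
\[
\tfrac12|x|^2+p(x)=\max_{\gamma\in\Gamma}\big(\langle x,\gamma\rangle-\tfrac12|\gamma|^2\big)
\]
is convex, and affine on each cell. For a positive definite matrix $H$ put $p_H(x):=p(H^{1/2}x)$ and $Z_H:=H^{-1/2}Z$. Then $D^2p_H=-H\LL^2+\nu_H$, where $\nu_H\geq0$ is carried by $Z_H$. The closed periodic set $Z_H$ meets every line in a set of length at most some $\ell<\infty$.

\emph{Step 2.} For fixed $H$ and $m$ we claim that
\begin{equation}\label{eq_small}
\sup_{c\in\mathcal C_m}|c^{-1}(rZ_H)|\to0\qquad\text{as }r\to0 .
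\end{equation}
Otherwise there are $\eps>0$, $r_j\to0$ and $c_j\in\mathcal C_m$ with $|c_j^{-1}(r_jZ_H)|>2\eps$. Fix $L>m\ell/\eps$. For large $j$, the curve $c_j$ spends time at least $\eps Lr_j$ in $r_jZ_H$ during some interval of length $Lr_j$. Rescale this arc by $1/r_j$ in space and in time, and translate it by a period of $Z_H$ into a fixed bounded set. Along a subsequence the rescaled arcs converge uniformly to an affine map on $[0,L]$ with speed at least $1/m$. By~\eqref{eq_usc} this map spends time at least $\eps L>m\ell$ in $Z_H$, which contradicts Step~1.

\emph{Step 3.} The finite convex functions on $\R^2$, with locally uniform convergence, form a completely metrizable space. Let $\mathcal U_m$ be the set of those $u$ for which there is an open set $O\subset\R^2$ with
\[
\sup_{c\in\mathcal C_m}|c^{-1}(O)|<2^{-m},\qquad\Delta u(\overline B_m\setminus O)<2^{-m}.
\]
The set $\mathcal U_m$ is open, since the measure of a compact set is upper semicontinuous under weak convergence. To prove that it is dense, it suffices to approximate a smooth function $u$ with $D^2u>0$.

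Fix $\delta\in(0,1/2)$. Cover $\overline B_m$ by finitely many closed squares $Q_i\subset B_{m+1}$ with disjoint interiors. Take them so small that there are constant matrices $H_i$ with
\[
(1-2\delta)D^2u\leq H_i\leq(1-\delta)D^2u\qquad\text{on }Q_i .
\]
Choose smooth functions $0\leq\chi_i\leq1$, compactly supported in the interior of $Q_i$, with $\sum_i\int_{Q_i}(1-\chi_i)\Delta u<\delta$. Put
\[
u_r(x):=u(x)+\sum_i\chi_i(x)\,r^2p_{H_i}(x/r).
\]
Then $u_r\to u$ uniformly as $r\to0$. The measure $D^2u_r$ is the sum of two parts. The first is a nonnegative measure carried by the compact set $Y_r:=\bigcup_i(Q_i\cap rZ_{H_i})$. The second has density $D^2u-\sum_i\chi_iH_i+O(r)$, where the error vanishes outside the squares. Hence for small $r$ the function $u_r$ is convex, and
\[
\Delta u_r(\overline B_m\setminus Y_r)\leq\delta+2\delta\int_{B_{m+1}}\Delta u+O(r).
\]
Choose first $\delta$ and then $r$ small. By~\eqref{eq_small}, \eqref{eq_usc} and the compactness of $\mathcal C_m$, a sufficiently small open neighborhood $O$ of $Y_r$ shows that $u_r\in\mathcal U_m$.

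\emph{Step 4.} By Baire's theorem, $\bigcap_m\mathcal U_m$ contains a nonaffine function $u$. Let $O_m$ be the corresponding open sets, and put $N:=\bigcup_j\bigcap_{m\geq j}O_m$. By the Borel--Cantelli lemma, $N$ carries $\Delta u$. Moreover $|c^{-1}(N)|=0$ for every $c\in\bigcup_m\mathcal C_m$. Each compact arc of a curve as in the statement belongs to this union after an affine change of parameter.
\end{proof}

\begin{corollary}\label{co_sharp}
There is a nonzero closed positive $(1,1)$-current in $\C^2$ which is not decomposable in patches lying on surfaces of class $C^{1,\omega}$. Consequently, $C^1$ cannot be replaced by $C^{1,\omega}$ in Theorems~\ref{th_currents}, \ref{th_varifolds} and~\ref{th_positive}.
\end{corollary}

\begin{proof}
Let $T:=dd^c(u\circ\operatorname{Re})$, with $u$ and $N$ as in Proposition~\ref{prop_sharp}. This current is closed and positive, hence calibrated. Its mass measure is a positive multiple of $\Delta u\otimes\LL^2$, so it is carried by $N+i\R^2$.

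Suppose that~\eqref{eq_decT} holds with patches on $C^{1,\omega}$ surfaces. By the equality case in Wirtinger's inequality, some such surface meets $N+i\R^2$ in a set of positive area along which its tangent planes are complex. Let $f(s,t)$ be a $C^{1,\omega}$ parametrization of the surface near a density point of that set. A complex line is not contained in $i\R^2$, so we may assume that $\partial_s\operatorname{Re}f\neq0$. By Fubini's theorem, one of the curves $s\mapsto\operatorname{Re}f(s,t)$ spends positive time in $N$. This contradicts Proposition~\ref{prop_sharp}.

The assertion about Theorem~\ref{th_varifolds} follows by considering the varifold associated with $T$ in Lemma~\ref{lm_lift}, together with Lemma~\ref{lm_firstvar} and Remark~\ref{rem_dec}.
\end{proof}

\end{document}
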